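\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Reducible and Seifert Dehn Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If one Dehn filling of a hyperbolic knot manifold is a non-trivial connected sum and another is Seifert fibred, then the two slopes are at distance at most two. This bound is sharp. When the Seifert filling is atoroidal, the distance is at most one unless the connected sum has a summand $L(2j+1,2)$.
\end{abstract}

Throughout, $M$ is a \emph{hyperbolic knot manifold}: a compact, connected, orientable $3$-manifold, bounded by a torus, whose interior has a complete hyperbolic metric of finite volume. We write $M(\alpha)$ for the Dehn filling along a slope $\alpha$, and $\Delta(\alpha,\beta)$ for the geometric intersection number of two slopes. \emph{Atoroidal} means containing no embedded incompressible torus.

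Suppose that $M(\beta)$ is reducible. By geometrisation, a non-hyperbolic filling $M(\alpha)$ is reducible, toroidal or Seifert fibred. The following bounds are known:
\begin{itemize}
\item $\Delta(\alpha,\beta)\le 1$ if $M(\alpha)$ is reducible \cite{GL};
\item $\Delta(\alpha,\beta)\le 1$ if $\pi_1(M(\alpha))$ is finite \cite{BGZ2};
\item $\Delta(\alpha,\beta)\le 2$ if $\pi_1(M(\alpha))$ has no non-abelian free subgroup \cite{BCSZ2};
\item $\Delta(\alpha,\beta)\le 2$ if $M(\alpha)$ is toroidal and Seifert fibred \cite{K};
\item $\Delta(\alpha,\beta)\le 3$ if $M(\alpha)$ is toroidal \cite{Oh}, \cite{Wu1};
\item $\Delta(\alpha,\beta)\le 4$ if $M(\alpha)$ is Seifert fibred and $\beta$ is a \emph{strict} boundary slope, that is, the slope of an essential surface other than a fibre or semi-fibre \cite[Corollary 1.5]{BCSZ2}.
\end{itemize}
In Dunfield's census \cite{Du}, the largest distance between a connected sum filling and an atoroidal Seifert filling is $2$. We prove that this is the true bound, with no strictness hypothesis. We also extend the bound $1$ of Boyer, Gordon and Zhang from finite fillings to all atoroidal Seifert fillings, outside one explicit family of connected sums.

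\begin{thm}\label{main}
Let $M$ be a hyperbolic knot manifold. Suppose that $M(\beta)$ is reducible but is not $S^1\times S^2$, and that $M(\alpha)$ is Seifert fibred. Then $\Delta(\alpha,\beta)\le 2$.

If $M(\alpha)$ is atoroidal, then $\Delta(\alpha,\beta)\le 1$ unless $\pi_1(M(\alpha))$ is infinite and $M(\beta)$ is a connected sum of two lens spaces, one of which is homeomorphic to $L(2j+1,2)$ for some $j\ge1$.
\end{thm}

Eudave-Mu\~noz and Wu \cite[\S4]{EW} construct infinitely many hyperbolic knot manifolds whose $1/3$-filling is $L(2,1)\#L(3,1)$ and whose $1$-filling is a small Seifert manifold. So the bound $2$ is attained, and since $L(3,1)\cong L(3,2)$, the exception is needed for $j=1$. We do not know whether it is needed for $j>1$.

\begin{cor}\label{cor}
If $M(\beta)$ is reducible but is not $S^1\times S^2$, and $\Delta(\alpha,\beta)\ge3$, then either $M(\alpha)$ is hyperbolic, or $\Delta(\alpha,\beta)=3$ and $M(\alpha)$ is toroidal.
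\end{cor}

The examples of the second kind are classified in \cite{K}. Boyer, Culler, Shalen and Zhang conjectured that every slope at distance more than $3$ from a reducible slope gives a hyperbolic filling \cite[Conjecture 1.8]{BCSZ2}. Corollary \ref{cor} proves this except when $M(\beta)\cong S^1\times S^2$. For that filling the conjecture follows from \cite[Theorem 2.0.3]{CGLS} and \cite{BGZ1} unless $M$ fibres over the circle with a planar fibre of slope $\beta$. Our method does not apply to this last case, and we leave it open.

As in \cite{BCSZ1} and \cite{BCSZ2}, we intersect a singular surface in $M(\alpha)$ with a planar surface of slope $\beta$ and study families of parallel edges. The discs of Lemma \ref{discs} are a version of the tight characteristic subsurfaces of \cite{BCSZ1}, and the idea of bounding the length of a family goes back to \cite{CL} and \cite{Li}. The improvement comes from controlling how the families fit together around a vertex. For this we prove an analogue of the theorem of Duncan and Howie on unique subwords \cite{DH}, using the stackings of Louder and Wilton \cite{LW}. The theorem of \cite{BGZ2} is used in the proof and is not reproved.

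\medskip
We now begin the proof of Theorem \ref{main}. Put $n=\Delta(\alpha,\beta)$, $\Gamma=\pi_1(M)$ and $\Pi=\pi_1(M(\alpha))$. By the bounds listed above, we may assume that $n\ge2$, that $M(\alpha)$ is irreducible and atoroidal, and that $\Pi$ is infinite. Then $M(\alpha)$ has a Euclidean or hyperbolic base orbifold $S^2(a_1,a_2,a_3)$, and the regular fibre $h\in\Pi$ is central and of infinite order.

If $b_1(M)\ge2$ then $n\le1$ by \cite[Proposition 5.1]{BGZ1}. So $b_1(M)=1$, and closed surfaces in $M$ separate. Incompressible surfaces in $M(\alpha)$ are horizontal, hence non-separating. Thus every closed essential surface in $M$ compresses in $M(\alpha)$. In particular $\beta$ is not a \emph{singular slope}: no closed essential surface compresses in $M(\beta)$ and stays incompressible in all fillings at distance at least $2$ from $\beta$.

Let $P$ be an essential surface of boundary slope $\beta$ with as few boundary components as possible. Since $b_1(M)=1$ and $\beta$ is not singular, the results of \cite{CGLS}, in the form given in \cite[Theorem 3.2, Propositions 4.1 and 4.2]{BCSZ2}, show that
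\begin{itemize}
\item $M(\beta)$ is a connected sum of two lens spaces, of orders $p,q\ge2$;
\item $P$ caps off to an essential $2$-sphere $\hat P\subset M(\beta)$;
\item no closed essential surface in $M$ is disjoint from $P$.
\end{itemize}
It remains to derive a contradiction from the assumption
\begin{equation}\tag{$*$}
n\ge3,\quad\text{or}\quad n=2\text{ and neither summand is of the form }L(2j+1,2).
\end{equation}
Set $\theta=\pi/3$ if $n\ge3$ and $\theta=\pi/2$ if $n=2$. In both cases $2n\theta\ge2\pi$.

The sphere $\hat P$ cuts $M(\beta)$ into punctured lens spaces $\hat X_1,\hat X_2$, of orders $p,q$ respectively, and $P$ cuts $M$ into $X_1,X_2$. We call the components of $\partial P$ \emph{punctures}. There are $2k$ of them, and $k\ge2$ because $M$ is hyperbolic. The core of the filling solid torus meets $\hat X_i$ in $k$ arcs, the \emph{strands}. Each strand corresponds to one annulus of $X_i\cap\partial M$. In the next three lemmas $X$ is either $X_1$ or $X_2$.

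The first assertion below comes from \cite[\S2.1]{CGLS}; see also the proof of \cite[Lemma 4.5]{BCSZ2}. Tangles with this property are classified in \cite{Wu2}.

\begin{lemma}\label{strands}
The exterior $X_J$ in $\hat X$ of any non-empty set $J$ of strands is a handlebody. Each strand generates $\pi_1(\hat X)$. If $n=2$, no product of three strands is trivial in $\pi_1(\hat X)$, whatever their orientations and allowing repetitions.
\end{lemma}

\begin{proof}
Take the union of $P$ with the annuli of the strands in $J$, push it into $X$, compress it inwards as far as possible, and discard spheres. The result is incompressible in $M$ and disjoint from $P$. It therefore has no closed component. It has fewer than $2k$ boundary components, so it consists of annuli parallel to the annuli of the strands not in $J$. Hence $X$ is obtained from balls and collars of those annuli by attaching $1$-handles. Filling in the strands not in $J$ turns the collars into balls, so $X_J$ is a handlebody.

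In particular, each strand closes up to the core of a Heegaard solid torus of the lens space $L(m,s)$ obtained by capping off $\hat X$. The Heegaard torus is unique up to isotopy \cite{BO}, so the strands represent $\pm1$ or $\pm s$ in $\Z/m$. If three such classes sum to zero, then $m=3$, or $s\equiv\pm2$, or $2s\equiv\pm1\pmod m$. In each case $m$ is odd and $L(m,s)\cong L(m,2)$.
\end{proof}

A \emph{tube} is a product $D\times I\subset X$, where $D$ is a punctured disc. We require that its \emph{ends} $D\times\partial I$ lie in $P$, that the punctures of $D$ sweep out annuli of $X\cap\partial M$, and that the outer boundary of $D$ sweeps out its frontier. The two ends are disjoint, so $D$ has at most $k$ punctures.

\begin{lemma}\label{annuli}
Every essential annulus $A$ in $(X,P)$ is the frontier of a tube.
\end{lemma}

\begin{proof}
The curves $\partial A$ cut $\hat P$ into two discs $E_0,E_1$ and an annulus $R$. The annulus $A$ cuts $\hat X$ into pieces $B$ and $V$, with $\partial B=A\cup E_0\cup E_1$ and $\partial V=A\cup R$. Let $V^+$ be $V$ with a $2$-handle attached along $R$. Then $B\cup V^+$ is a lens space, so one of $B,V^+$ is a ball.

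Suppose that $B$ is not a ball. Then $\partial B$ is an essential sphere in $M(\beta)$, so $R$ contains no puncture, by the minimality of $P$. Thus $V\subset X$. As $A$ is incompressible and $X$ is a handlebody, $V$ is a solid torus. Since $V^+$ is a ball, $A$ is parallel to $R$, a contradiction.

So $B$ is a ball and $V^+$ is a punctured lens space. Let $J$ be a non-empty set of strands in $B$, with exterior $B_J$ in $B$. Then $X_J=B_J\cup_AV$ is a handlebody. The annulus $A$ is incompressible in $V$, since $V^+$ contains no non-separating sphere. It is incompressible in $B_J$, since $X_J$ contains no punctured lens space. It follows that $B_J$ and $V$ are handlebodies, and that the core $c$ of $A$ is primitive in one of them. Now $V$ is a solid torus around which $c$ winds at least twice, so $c$ is primitive in $B_J$.

Let $g\ge1$ be the number of strands in $B$. The genus $g$ handlebody $B\cap X$ carries $g+1$ disjoint curves, namely $c$ and the meridians of these strands. We have shown that attaching $2$-handles along any proper subset of them gives a handlebody. By Gordon's theorem \cite[Theorem 2]{Go}, such a system is standard: the handlebody is $D\times I$ with $D$ planar, and the curves are $\partial D\times\{1/2\}$. So $B\cap X$ is a tube.
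\end{proof}

A \emph{line} will mean a boundary component of the universal cover $\wt M$.

\begin{lemma}\label{cases}
Either $X$ is a twisted $I$-bundle over a punctured projective plane, with horizontal boundary $P$, or it has the following property.
\begin{itemize}
\item[\rm(T)] If two lifts $\wt P,\wt P'$ of $P$ in the boundary of a lift of $X$ meet a common line, then some lift of a tube has its ends in $\wt P$ and $\wt P'$ and meets exactly those lines which meet both.
\end{itemize}
Hence, after renumbering, one of the following holds:
\begin{itemize}
\item[\rm(a)] neither $X_1$ nor $X_2$ is such an $I$-bundle, and both satisfy {\rm(T)};
\item[\rm(b)] $X_1$ is such an $I$-bundle, while $X_2$ is not and satisfies {\rm(T)};
\item[\rm(c)] both are such $I$-bundles.
\end{itemize}
\end{lemma}

\begin{proof}
If only one line meets both $\wt P$ and $\wt P'$, use a neighbourhood of the corresponding annulus of $X\cap\partial M$. Otherwise the common stabiliser $H$ of $\wt P$ and $\wt P'$ contains conjugates of $\beta$ from two different lines, so it is non-abelian. By the characteristic submanifold theorem \cite{JS}, \cite{Jo}, there is an essential $I$-bundle $\Sigma$ in $(X,P)$ having a lift which runs from $\wt P$ to $\wt P'$ and has stabiliser $H$.

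Each frontier annulus of $\Sigma$ cuts off a tube, by Lemma \ref{annuli}. If $\Sigma$ lies in none of these tubes, then $X$ is the union of $\Sigma$ and the tubes, and so is an $I$-bundle. Its base is a punctured projective plane because $P$ is connected and planar.

If $\Sigma$ lies in a tube $D\times I$, the corresponding lift of the tube also runs from $\wt P$ to $\wt P'$, and so has stabiliser $H$. A line meeting both $\wt P$ and $\wt P'$ gives an element of $H=\pi_1(D)$ which is peripheral in $\pi_1(P)$. The outer boundary of $D$ is not peripheral in $P$, so this line meets the lifted tube.
\end{proof}

\section{Proof of Theorem \ref{main} in case (a) of Lemma \ref{cases}}

We set up the argument for cases (a) and (b) together. In case (a) let $F=P$. In case (b) let $F$ be the punctured projective plane at the core of $X_1$. Put $r=|\partial F|$, so that $r=2k$ in case (a) and $r=k$ in case (b).

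Let $\mathcal T$ be the tree dual to the lifts of $F$. Since strands are homotopically non-trivial, each line projects to a bi-infinite geodesic in $\mathcal T$, its \emph{axis}. We call the vertices of an axis \emph{letters}. Fix a line $\ell_0$. Its stabiliser translates its axis by multiples of $r$.

A \emph{segment of length} $N\ge1$ is an oriented subpath of an axis, consisting of $N$ consecutive letters and the $N+1$ edges of the axis incident to them. The $N-1$ edges between these letters are its \emph{joints}. We regard the letters, joints and segments of $\ell_0$ modulo translation by $r$, so $\ell_0$ has $2r$ segments of each length. Two of them are \emph{equivalent} if an element of $\Gamma$ carries one to the other. A segment is \emph{unique} if it is equivalent to no other. Equivalence is compatible with reversal and with passing to corresponding subsegments.

\begin{lemma}\label{discs}
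Let $\sigma$ be a segment. There is a punctured disc $D_\sigma\subset P$ with at most $k$ punctures, and a lift $\wt D_\sigma$ in the lift of $P$ through which $\sigma$ leaves its last letter, such that the lines whose axes contain $\sigma$ are exactly those meeting $\wt D_\sigma$.

The segments equivalent to $\sigma$ correspond bijectively to the punctures of $D_\sigma$. In particular a unique segment lies on only one line. No segment is equivalent to its reverse.
\end{lemma}

\begin{proof}
For length one, the first assertion is (T). Suppose that $\sigma'$ is obtained by adding a letter to the end of $\sigma$. Move $\wt D_\sigma$ into the lift of $P$ through which $\sigma'$ enters the new letter. In case (a) it is already there. In case (b) use the $I$-bundle $X_1$, which acts on $P$ by a free involution $\tau$. In this lift of $P$ we also have an end $\wt D'$ of the lifted tube given by (T) for the new letter.

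If either disc has only one puncture, then only one line contains $\sigma'$, and a once-punctured disc will do. Otherwise give $P$ a hyperbolic metric with geodesic boundary, $\tau$-invariant in case (b), and make the outer boundaries of both discs geodesic. The intersection of the two lifts is convex, so it covers a component $C$ of the intersection of the two discs in $P$. These discs have at most $k$ punctures each and have a puncture in common, so some puncture lies outside both. Hence $C$ is a punctured disc. Carrying $C$ through the tube gives $D_{\sigma'}$.

A segment of $\ell_0$ of given length is determined by the side $X_i$ of its last letter and the puncture through which it leaves that letter. This gives the stated bijection.

If a segment were equivalent to its reverse, the same would hold for its central subsegment of length one or two. Length one is impossible because the ends of a tube are disjoint. Length two is impossible in case (a), where consecutive letters lie on different sides of $P$. In case (b) it would imply that $C$ and $\tau C$ have the same punctures. They would then be the same component of $D'\cap\tau D'$. But $\tau$ extends to a free involution of $\hat P$, which cannot preserve a disc.
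\end{proof}

Let $\nu(N)$ be the number of equivalence classes of segments of length $N$, counted up to reversal.

\begin{lemma}\label{growth}
If $\nu(N)<r$ then $\nu(N+1)>\nu(N)$.
\end{lemma}

\begin{proof}
Deleting the last letter maps the $2\nu(N+1)$ classes of length $N+1$ onto the $2\nu(N)$ classes of length $N$. Suppose that this map is a bijection. Then in the previous proof, whenever $\sigma$ has length $N$, the disc $C$ contains all the punctures of the transported disc $D_\sigma$, and so is isotopic to it. Thus every line containing $\sigma$ also contains $\sigma'$. It follows that lines which share a segment of length $N$ have the same axis.

As $\nu(N)<r$, we can choose $\sigma$ of length $N$ so that $D_\sigma$ has at least two punctures. Let $t$ be an element of the stabiliser of $\ell_0$ which translates it by $r$ in the direction of $\sigma$. The disc $\wt D_\sigma$ can be carried along the axis, through product regions, onto $\wt D_{t\sigma}=t\wt D_\sigma$. So these two lifts have the same stabiliser $H$, which fixes the axis pointwise. Moreover, if $\delta\in H$ represents the outer boundary of $D_\sigma$, then $t\delta t^{-1}$ is conjugate in $H$ to $\delta^{\pm1}$.

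Hence $\delta$ commutes with an element which translates the axis. Together they generate $\Z^2$, so they stabilise a line, since $M$ is hyperbolic. This line has the same axis, so it meets $\wt D_\sigma$, and $\delta$ is a power of the corresponding conjugate of $\beta$. But the outer boundary of $D_\sigma$ has at least two punctures on each side, so it is not peripheral in $P$.
\end{proof}

Consequently $\nu(N)\ge\min(N,r)$. In case (a) we have $\nu(1)\ge2$, and so $\nu(N)\ge\min(N+1,r)$.

We next look for two disjoint unique segments. Let $\lambda\colon S^1\to\Theta$ be an immersed loop in a finite graph which is not a proper power. By \cite[\S3]{LW}, $\lambda$ lifts to an embedding $S^1\to\Theta\times\mathbb R$. Call a point of $S^1$ a \emph{top} (or \emph{bottom}) if it is the highest (or lowest) point in its fibre. Two different lifts to $S^1$ of a path in $\Theta$ never coincide at any time, so one stays above the other. Therefore:
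\begin{itemize}
\item[(S)] A path in $S^1$ through both a top and a bottom is the only lift of its image.
\end{itemize}
Applied to the top and bottom over the vertex of a rose, this gives the theorem of \cite{DH}. It states that a cyclically reduced cyclic word $W$ of length at least two, which is not a proper power, splits as $U_1U_2$, where each $U_i$ occurs exactly once in $W^{\pm1}$.

The relevant words here may be proper powers, and Lemma \ref{growth} is what allows us to handle them. In the next two lemmas, \emph{cells} are either letters or joints. A \emph{run} of $N$ letters is a segment of length $N$, and a run of $N$ joints is a segment of length $N+1$. A divisor $g$ of $r$ is \emph{rigid} if each run of $g$ cells is equivalent only to translates of itself by multiples of $g$.

\begin{lemma}\label{blocks}
Suppose that $g_0<r$ is rigid and that, for $g_0\le N<r$, the runs of $N$ cells fall into more than $N$ classes up to reversal. Then there are two unique runs with no cell in common.
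\end{lemma}

\begin{proof}
Let $g\ge g_0$ be the largest rigid proper divisor of $r$. The positively oriented runs of $g$ cells fall into more than $g$ classes. So two inequivalent ones start at positions congruent modulo $g$. Cut $\ell_0$ into \emph{blocks} of $g$ cells at all positions in this congruence class. The classes of the blocks form a non-constant positive cyclic word $W'$ of length $r/g$. Let $d\ge2$ be its least period.

We claim that $dg$ is rigid. A run of $dg$ cells contains a run of $g$ cells, so any equivalent run is its translate by a multiple $jg$ of $g$. The run contains at least $d-1$ consecutive blocks. So $W'$ agrees with its shift by $j$ in $d-1$ consecutive places. Any $d$ consecutive places of $W'$ contain the same symbols with the same multiplicities, so the two words agree everywhere. Thus $d$ divides $j$, proving the claim.

By the choice of $g$ we have $dg=r$, so $W'$ is not a proper power. Split it as $U_1U_2$ as above. The corresponding runs are unique, because $g$ is rigid.
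\end{proof}

\begin{lemma}\label{two}
Take the cells to be letters in case {\rm(a)} and joints in case {\rm(b)}. Then there are two unique runs with no cell in common.
\end{lemma}

\begin{proof}
The oriented classes of the cells of $\ell_0$ spell a cyclic word $W$ of length $r$ in a free group, with reversal as inversion. It is cyclically reduced. In case (a) this holds because consecutive letters lie on different sides. In case (b) it holds because a cancellation would make a letter equivalent to its reverse. Equivalent runs spell the same word, so we are done if $W$ is not a proper power.

Otherwise let $g_0<r$ be the least period of $W$. If two runs of $g_0$ cells are equivalent, then the bi-infinite words which extend them agree. Since $W$ is not conjugate to $W^{-1}$, the runs are translates of each other, by a multiple of $g_0$. So $g_0$ is rigid. The other hypothesis of Lemma \ref{blocks} follows from Lemma \ref{growth}.
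\end{proof}

We now bring in $M(\alpha)$. Let $Z\subset\operatorname{int}M$ be a $\pi_1$-injective surface with non-abelian free fundamental group. Consider maps $f\colon S\to M(\alpha)$, where $S$ is a disc or an annulus and $f(\partial S)\subset Z$. We require the preimage of the filling solid torus to be a union of discs, the \emph{vertices}, each mapped homeomorphically to a meridian disc. Choose $f$ with as few vertices as possible, keeping fixed $f|\partial S$ and, for an annulus, the homotopy class of the image of a spanning arc. If at least one vertex remains, call $f$ a \emph{diagram} for $Z$.

\begin{lemma}\label{exists}
There is a diagram for $Z$.
\end{lemma}

\begin{proof}
Suppose not. Considering discs, we see that $\pi_1(Z)\to\Pi$ is injective. Choose $z\in\pi_1(Z)$ which is loxodromic in $\Gamma$. As $h$ is central, there is a singular annulus in $M(\alpha)$ from $z$ to itself whose spanning arc represents $h$. We may take this annulus to have no vertices. So $h$ is the image of some $\gamma\in\Gamma$ commuting with $z$.

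The centraliser of $z$ in $\Gamma$ is cyclic, so $\gamma^i=z^j$ with $i\ne0$. Then $z^j$ is central in $\pi_1(Z)$, so $j=0$ and $h^i=1$. This contradicts the fact that $h$ has infinite order.
\end{proof}

Take $Z$ to be a parallel copy of the interior of $P$ inside $X_2$, and let $f$ be a diagram. Let $S^\circ$ be $S$ with the interiors of the vertices removed. We may arrange that the boundary of each vertex crosses each component of $\partial F$ exactly $n$ times, that $f|S^\circ$ is transverse to $F$, and that no circle of $f^{-1}(F)$ bounds a disc in $S^\circ$.

The arcs of $f^{-1}(F)$ are the edges of a graph in the interior of $S$. Its \emph{faces} are the components of $S^\circ$ cut along the edges. They meet the vertices in \emph{corners}. The $nr$ corners at a vertex read the letters of $\ell_0$, $n$ times over. A \emph{bigon} is a disc face with two corners.

Each edge lifts to an arc in $\wt M$ joining two \emph{different} lines. Indeed, otherwise the edge is homotopic in $F$ into a component of $\partial F$, and $\partial S^\circ$ crosses this component in opposite directions at the two ends of the edge. The ends then lie on different vertices, mapped with opposite orientations. A loop enclosing these two vertices and the edge is null-homotopic in $M$, so both vertices can be removed, contrary to minimality.

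It follows that if $N$ consecutive corners at a vertex lie in bigons, then the corresponding segment of length $N$ lies on a second line, and so is not unique.

If each corner $c$ is given an angle $\angle c$, then Euler's formula reads
\[
2\pi\chi(S)=\sum_{\text{vertices }v}\Big(2\pi-\sum_{c\in v}\angle c\Big)+\sum_{\text{faces }\phi}\Big(2\pi\chi(\phi)-\sum_{c\in\phi}(\pi-\angle c)\Big).
\]
A face containing a component of $\partial S$ has corners and is not a disc. Since $\chi(S)\ge0$, we conclude:
\begin{itemize}
\item[(E)] It is impossible to choose angles less than $\pi$ so that the angles at each vertex sum to at least $2\pi$ and the exterior angles $\pi-\angle c$ of each disc face sum to at least $2\pi$.
\end{itemize}

\begin{lemma}\label{count}
There do not exist two unique segments with no letter in common.
\end{lemma}

\begin{proof}
Suppose that there do. Give the corners of bigons angle $0$ and all other corners angle $\theta$. Around each vertex we see $2n$ disjoint copies of the two segments, and each copy contains a corner which is not in a bigon. So the angle sum at the vertex is at least $2n\theta\ge2\pi$.

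The corners of a disc face give a product of strands which is trivial in some $\pi_1(\hat X_i)$. By Lemma \ref{strands}, a disc face other than a bigon has at least three corners, and at least four if $n=2$. So the exterior angles of every disc face sum to at least $2\pi$. This contradicts (E).
\end{proof}

In case (a), Lemmas \ref{two} and \ref{count} contradict each other. This proves Theorem \ref{main} in that case. \qed

\section{Proof of Theorem \ref{main} in case (b) of Lemma \ref{cases}}

Now $r=k$, the letters correspond to the strands of $X_2$, and the joints to the strands of $X_1$. The two segments given by Lemma \ref{two} may share a letter, so more work is needed.

If $\nu(1)=1$, then a single tube $D\times I$, with ends $D_0$ and $D_1$, contains all the strands of $X_2$. In this situation call a joint \emph{straight} if its strand connects $D_0$ to $D_1$, and \emph{turning} otherwise. There are equally many joints connecting $D_0$ to $D_0$ and $D_1$ to $D_1$, say $s$ of each.

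\begin{lemma}\label{special}
We have $\nu(1)=1$ and $2s\in\{0,2,k\}$.
\end{lemma}

\begin{proof}
Suppose not. We shall find two unique segments with no letter in common, contradicting Lemma \ref{count}.

First we define a loop $\lambda$ of length $k$ in a graph $\Theta$. If $\nu(1)\ge2$, the vertices and edges of $\Theta$ are the classes of letters and of joints, up to reversal, and $\lambda$ is traced out by $\ell_0$. If $\nu(1)=1$, then $\Theta$ is a rose with three petals, one for straight joints and one for each kind of turning joint. To define $\lambda$, orient the straight joints from $D_1$ to $D_0$, and choose one of the two orientations for each class of turning joints. This is possible by Lemma \ref{discs}.

In both situations equivalent segments trace the same path in $\Theta$, and an oriented edge of $\Theta$ determines the oriented classes of the letters at its ends. As no letter is equivalent to its reverse, $\lambda$ is immersed. Also $\nu(2)\ge\min(3,k)$, so $\nu(N)>N$ for $2\le N<k$.

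Suppose that $\lambda$ is a proper power, with least period $g$. Then $2\le g<k$. We check that $g$ is rigid, with letters as cells. If a segment of length $g$ is equivalent to its translate by $j$, then the edge sequence of $\lambda$ agrees with its shift by $j$ in $g-1$ consecutive places. As in Lemma \ref{blocks}, the two agree everywhere, so $g$ divides $j$. If the segment is equivalent to an oppositely oriented one, translate the latter by a multiple of $g$ so that the two overlap. The overlap traces a path equal to its own reverse. At its centre is an edge of $\Theta$ equal to its reverse or a letter equivalent to its reverse, and both are impossible. So $g$ is rigid, and Lemma \ref{blocks} gives the required segments.

Suppose now that $\lambda$ is not a proper power, so that (S) applies. There are three possibilities.

\emph{(i) $\nu(1)\ge2$.} Take the top and bottom letters over each of two vertices of $\Theta$; the top and bottom over a vertex may coincide. These letters can be grouped into two pairs, each consisting of a top and a bottom, which span segments with no letter in common. Both segments are unique by (S).

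\emph{(ii) $\nu(1)=1$, $s\ge2$ and $k-2s\ge2$.} The tops and bottoms over the midpoints of the three petals are six different joints. Number them $1,\dots,6$ in cyclic order. Up to rotation and reflection their pattern is $TTTBBB$, $TTBTBB$ or $TBTBTB$. In each pattern, both $\{3,4\}$ and $\{6,1\}$ consist of a top and a bottom. The segments spanned by these two pairs are unique by (S). They have no letter in common, because joints $2$ and $5$ lie between them.

\emph{(iii) $\nu(1)=1$, $s\ge2$ and $k-2s=1$.} The segment of length two containing the straight joint is unique. The remaining $k-2$ letters form a segment $\sigma$ whose joints are all turning. The only other translates of $\sigma$ with this property are those by $\pm1$, and these begin with the opposite oriented letter. An oppositely oriented segment equivalent to $\sigma$ would overlap it, since $k-2>k/2$, and the overlap would be equivalent to its reverse. So $\sigma$ is unique as well.
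\end{proof}

Let $V$ be the closure of $X_2\setminus(D\times I)$. It has torus boundary and free fundamental group, so it is a solid torus. The frontier of the tube winds $q$ times around $V$. If $q=2$ then $X_2$ is an $I$-bundle, so $q\ge3$. By $(*)$, $q\ge4$ if $n=2$. In either case
\begin{equation}\label{angle}
\theta\le\pi-2\pi/q .
\end{equation}

We now use a finer graph. Let $D'=D\times\{1/2\}$. Cutting $M\setminus\operatorname{int}V$ along $D'$ gives a copy of $X_1$, in which the two sides of $D'$ become $D_0$ and $D_1$. Let $Z$ be the interior of $D\times\{1/4\}$; its fundamental group is free of rank $k\ge2$.

By Lemma \ref{exists} there is a diagram $f$ for $Z$. We now call its vertices \emph{$\alpha$-vertices}. Without changing their number, arrange that $f^{-1}(V)$ is a union of as few discs as possible, each mapped to a meridian disc of $V$ whose boundary crosses $\partial D'$ exactly $q$ times. These discs are the \emph{$V$-vertices}. Make $f$ transverse to $D'$, remove trivial circles as before, and take the arcs of $f^{-1}(D')$ as edges. The corners at an $\alpha$-vertex now read the joints of $\ell_0$, $n$ times over. Each of the $q$ corners at a $V$-vertex crosses the annulus $P\cap V$ between $D_0$ and $D_1$.

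The cancellation argument of Section 1 applies to both kinds of vertex. Thus an edge between $\alpha$-vertices lifts to an arc joining different lines, and an edge between $V$-vertices is not homotopic in $D'$ into the outer boundary of $D'$.

Say that a disc face has \emph{type} $(j,x)$ if it has $j$ corners at $\alpha$-vertices and $x$ corners at $V$-vertices. Since $\pi_1(\hat X_1)=\Z/2$, the number $j$ is even. If $j=0$, the boundary of the face is a loop in $P$ made of essential arcs lying alternately in $D_0$ and $D_1$. Such a loop is essential in $P$, and hence in $X_1$, which is impossible. So $j\ge2$. We need two further observations.
\begin{itemize}
\item If consecutive corners at an $\alpha$-vertex all lie in faces of type $(2,0)$, then the corresponding run of joints lies on a second line, and so is not unique.
\item In a face of type $(2,1)$, one edge joins the two $\alpha$-corners, and the other two edges lie one in $D_0$ and one in $D_1$. So one $\alpha$-corner is straight and the other is turning.
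\end{itemize}

Give every $V$-corner angle $2\pi/q$. Give angle $0$ to the corners of faces of type $(2,0)$ and to the straight corner of each face of type $(2,1)$. Give all other $\alpha$-corners angle $\theta$. The exterior angles of a disc face then sum to
\[
\begin{array}{ll}
2\pi & \text{for type }(2,0),\\
2\pi-\theta+(\pi-2\pi/q) & \text{for type }(2,1),\\
2(\pi-\theta)+x(\pi-2\pi/q) & \text{for type }(2,x)\text{ with }x\ge2,\\
\text{at least }4(\pi-\theta) & \text{when }j\ge4.
\end{array}
\]
By \eqref{angle} and $\theta\le\pi/2$, each of these is at least $2\pi$.

The angle sum at a $V$-vertex is $2\pi$. Consider an $\alpha$-vertex, and recall that $2s\in\{0,2,k\}$.

If $2s=0$ or $2s=k$, there are no faces of type $(2,1)$. Each of the $2n$ copies of the two runs of joints given by Lemma \ref{two} then contains a corner of angle $\theta$.

If $2s=2$, each of the two turning joints is the only one of its kind, and is therefore a unique run. So none of the $2n$ turning corners lies in a face of type $(2,0)$, and all of them have angle $\theta$.

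In both cases the angle sum is at least $2n\theta\ge2\pi$. This contradicts (E), and proves Theorem \ref{main} in case (b). \qed

\section{Proof of Theorem \ref{main} in case (c) of Lemma \ref{cases}}

Here $P$ is a semi-fibre and Lemma \ref{growth} has no analogue, so we argue homologically. We have $\pi_1(M(\beta))=\langle u,v\mid u^2,v^2\rangle$. A class $\beta^*\in\pi_1(\partial M)$ dual to $\beta$ maps to a conjugate of $(uv)^k$. Hence
\[
G=\Gamma/\langle\!\langle\alpha,\beta\rangle\!\rangle=\langle u,v\mid u^2,\ v^2,\ (uv)^{kn}\rangle
\]
is dihedral of order $2kn$, where $kn\ge4$. The image $w$ of $\beta^*$ is a rotation of order $n\ge2$, and it generates a normal subgroup of $G$.

Let $K$ be the kernel of $\Pi\to G$. It is the normal closure of $\beta$, so $H_1(K)$ is generated as a $G$-module by the class of $\beta$. This class is fixed by $w$, because $\beta^*$ commutes with $\beta$. As $\langle w\rangle$ is normal, \emph{$w$ acts trivially on $H_1(K)$}.

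The group $\Pi$ is generated by its three exceptional fibres, so one of them maps to a reflection in $G$. The central element $h$ is a power of this fibre, and reflections are not central, so $h$ maps to $1$. Thus $\Pi\to G$ factors through the triangle group
\[
\langle x_1,x_2,x_3\mid x_1^{a_1},\ x_2^{a_2},\ x_3^{a_3},\ x_1x_2x_3\rangle .
\]
After renumbering, $x_1$ and $x_2$ map to reflections, and $x_3$ maps to a generator of the rotation subgroup. By the Riemann--Hurwitz formula, the corresponding $G$-cover of $S^2(a_1,a_2,a_3)$ has underlying surface $S^2$. For $i=1,2$ it has $kn$ points of order $a_i/2$ above the $i$th cone point, and the rotation subgroup permutes these simply transitively.

Suppose that a prime $l$ divides $a_i/2$, where $i=1$ or $2$. Abelianise the orbifold group of the cover and kill the loops around all the other cone points. This gives a $G$-equivariant surjection
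\[
H_1(K)\longrightarrow(\Z/l)^{kn}/\langle(1,\dots,1)\rangle ,
\]
where $w$ permutes the coordinates freely. Since $kn\ge3$, the element $w$ acts non-trivially on the target, a contradiction.

Therefore $a_1=a_2=2$. The base orbifold of $M(\alpha)$ is then spherical, contrary to our assumptions. This settles case (c) and completes the proof of Theorem \ref{main}. Corollary \ref{cor} follows from Theorem \ref{main}, geometrisation, and the bounds for reducible and toroidal fillings listed at the start. \qed

\end{document}
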